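\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bl}{\mathbf{l}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\av}{av}

\title{Exponential Complexity of the TAP Equations\\ throughout the Spin Glass Phase of the SK Model}
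\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of solutions of the Thouless--Anderson--Palmer equations for the Sherrington--Kirkpatrick model without external field. Bray and Moore predicted in 1980 that this number is exponentially large at every temperature below the critical one. We prove that this holds with probability exponentially close to one. The solutions we obtain are macroscopically separated, satisfy Plefka's condition strictly, and have free energy arbitrarily close to the Parisi value. Above the critical temperature the solution is unique, so the threshold is sharp.
\end{abstract}

\tableofcontents

\section{Introduction and Main Results}

Thouless, Anderson and Palmer \cite{TAP} proposed to describe the states of the Sherrington--Kirkpatrick (SK) model by a system of equations for the magnetizations. Bray and Moore \cite{BM} counted its solutions by a non-rigorous Kac--Rice computation, and concluded that there are exponentially many as soon as the inverse temperature $\beta$ exceeds one. Their paper is a starting point of the study of complexity in spin glasses. For spherical models that study has become rigorous, even for typical counts \cite{ABC,Subag}. To our knowledge, the original prediction has remained open. The purpose of this work is to prove it.

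Let $W$ be an $N\times N$ GOE matrix, with variance $1/N$ off the diagonal and $2/N$ on it. For $x,y\in\R^N$ write
\[
\av(x)=\frac1N\sum_{i=1}^Nx_i,\qquad \ip{x,y}=\av(xy),\qquad \|x\|^2=\ip{x,x},
\]
where products and functions of vectors are taken coordinatewise. The TAP equations are
\begin{equation}\label{eq:TAP}
m=\tanh\bigl(\beta Wm-\beta^2(1-\|m\|^2)m\bigr),\qquad m\in(-1,1)^N.
\end{equation}
Their solutions are the critical points of the TAP free energy
\[
F(m)=\frac\beta2\ip{m,Wm}+\av(\mathrm{Ent}(m))+\frac{\beta^2}4(1-\|m\|^2)^2,
\]
where $\mathrm{Ent}(t)$ is the entropy of a $\pm1$ variable with mean $t$. A solution is regarded as physically meaningful only if it obeys Plefka's condition $\beta^2\|1-m^2\|^2\le1$ \cite{Plefka}. For $\beta>1$ this rules out the trivial solution $m=0$.

To state the result we recall the Parisi formula. For a probability measure $\mu$ on $[0,1]$, set $\zeta(s)=\mu([0,s])$ and let $\Phi$ solve
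\begin{equation}\label{eq:PDE}
\partial_s\Phi+\frac{\beta^2}2\bigl(\Phi_{xx}+\zeta(s)\Phi_x^2\bigr)=0,\qquad \Phi(1,x)=\log\cosh x.
\end{equation}
The limiting free energy $\mathcal P_\beta$ is the minimum over $\mu$ of $\log2+\Phi(0,0)-\frac{\beta^2}2\int_0^1s\zeta(s)\,ds$ \cite{Talagrand}. The minimizer $\mu_\beta$ is unique \cite{ACunique}. We denote by $q_*$ the largest point of its support.

\begin{theorem}\label{thm:main}
Let $\beta>1$ and $\eta>0$. There is $c>0$ such that the following holds for all large $N$ with probability at least $1-e^{-cN}$. The equations \eqref{eq:TAP} have at least $e^{cN}$ solutions, at mutual $\|\cdot\|$-distance at least $c$, each of which satisfies
\[
\beta^2\|1-m^2\|^2\le1-c,\qquad \bigl|\|m\|^2-q_*\bigr|\le\eta,\qquad |F(m)-\mathcal P_\beta|\le\eta.
\]
The same is true if the diagonal of $W$ is set to zero.
\end{theorem}

The next proposition shows that the threshold $\beta=1$ is sharp. It is much easier, and we make no claim of priority for it.

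\begin{proposition}\label{prop:high}
If $0<\beta<1$, then with probability at least $1-e^{-cN}$, for some $c>0$ and all large $N$, the only solution of \eqref{eq:TAP} is $m=0$.
\end{proposition}

Besides standard tools, Theorem \ref{thm:main} relies on the following result from a recent preprint of Lopatto. For $\beta$ close to one, the interval support and the atom were obtained earlier by Zhou \cite{Zhou}.

\begin{theorem}[{\cite[Theorem 1.1]{Lopatto}}]\label{thm:FRSB}
For every $\beta>1$ we have $0<q_*<1$ and $\operatorname{supp}\mu_\beta=[0,q_*]$. The measure $\mu_\beta$ is the sum of a measure with a smooth density on $[0,q_*]$ and an atom at $q_*$ whose mass lies in $(0,1)$.
\end{theorem}

\begin{remark}
Bray and Moore also proposed a value for the exponential growth rate. We prove that the typical rate is positive, but we do not identify it. We also do not determine the index of the critical points that we construct.
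\end{remark}

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|}
\hline
Paper & Object & Conclusion\\ \hline
\cite{FMM} & TAP equations, planted model & upper bound on the mean count\\ \hline
\cite{BCG} & Hessian of $F$ & asymptotics of the determinant\\ \hline
\cite{Boursier} & generalized TAP functional & lower bounds on (conditional) mean counts\\ \hline
\cite{Boursier2,Pei} & generalized TAP functional & critical points at upper deviations\\ \hline
\cite{Montanari} & TAP equations, full RSB & an approximate solution\\ \hline
\cite{ADLO,DGZ} & one-flip stable configurations & moment computations at $\beta=\infty$\\ \hline
This paper & TAP equations, every $\beta>1$ & typically $e^{cN}$ exact solutions\\ \hline
\end{tabular}
\caption{Rigorous results related to the prediction of Bray and Moore.}\label{table}
\end{table}

We end with a comparison to earlier work, summarized in Table \ref{table}. At low temperature, TAP equations have been derived in an approximate sense for the equilibrium states of generic models \cite{AJ}, and a generalized TAP functional is known to represent the free energy \cite{CPS}. These results do not produce exponentially many solutions. The counting results at positive temperature concern expectations, and a large expectation gives no lower bound for a typical sample. The typical count has been studied by the replica method; see \cite{DL} and the references there. Closest to us is Boursier \cite{Boursier}, who bounds from below the mean number of generalized TAP states of mixed models conditionally on a chain of ancestors, and suggests that such a conditional mean gives the typical count. We also condition on an ancestor, and we prove the second moment estimate that justifies doing so.

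Our starting point is the method of Chen, Lu and Sen \cite{CLS} for the mean number of critical points of a $p$-spin Hamiltonian with a single-site potential. They view the Hessian as a GOE matrix plus a diagonal matrix that depends on the configuration. Its determinant, and then the whole Kac--Rice weight, becomes a functional of the empirical measure of the coordinates, which they integrate by large deviations under a tilted product measure. The function $F$ has this structure with $p=2$, although it lies outside their assumptions. We apply the idea to the joint empirical measure of an ancestor and one or two solutions.

Several other ideas are borrowed. The ancestor is the output of Montanari's incremental algorithm \cite{Montanari}, which was inspired by \cite{SubagFRSB}. Conditioning a second moment on an iteration is due to Bolthausen \cite{Bolthausen} and to Ding and Sun \cite{DS}. Improving a weak second moment bound by concentration goes back to Frieze \cite{Frieze}. Uniform control of a TAP Hessian near a given point appears in \cite{CFM}. What is new is the choice of the empirical law in Section \ref{sec:profile}, the inequality of Section \ref{sec:pair}, and the perturbation in Section \ref{sec:exact} that makes the solutions nondegenerate.

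\section{Notation and Structure}

\subsection{Notations}

\begin{itemize}
\item We work with the fields $h\in\R^N$, and always write $m=\tanh h$ and $\alpha=\beta(1-m^2)$, for vectors and for scalars. Then \eqref{eq:TAP} reads $\Theta(h)=0$, where
\[
\Theta(h)=h/\beta+\beta(1-\|m\|^2)m-Wm.
\]
\item With $x\otimes y=xy^\top/N$, the Jacobian is
\begin{equation}\label{eq:jac}
D\Theta(h)=\beta^{-1}(I-TA),\qquad A=\diag(\alpha),\quad T=W-\av(\alpha)I+2\beta\,m\otimes m.
\end{equation}
\item The standard Gaussian measure on $\R$ is $\gamma$, and $\gamma_\rho$ is the law of two standard Gaussians with correlation $\rho$. Relative entropy is denoted by $\KL$.
\item The constants $c,C>0$ may change from line to line. In Sections \ref{sec:profile} and \ref{sec:pair} there is a small parameter $\eps$, and constants depending on it are written $c_\eps,C_\eps$. A function of $(\omega,v)$ is $O(\eps^j)$ if it is bounded by $C\eps^j(1+|v|)^C$ uniformly in $\omega$. It is $o(\eps^j)$ if $C\eps^j$ can be replaced by a constant that is $o(\eps^j)$. The same applies to functions of $(\omega,v,v')$.
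\end{itemize}

\subsection{Sketch of Proof: New Challenges}

\noindent\textbf{Challenge 1: Choosing which solutions to count.}
The empirical law of the dominant solutions is not explicit, so we count a special family. We follow the Parisi solution up to a time $q_0\approx q_*-\eps^2$, which gives an ancestor $\bar m$, and look for solutions at distance $\eps$ from it. Marginal stability of the Parisi solution makes this local problem nearly critical for every $\beta>1$, so it can be expanded in $\eps$.

The natural candidate for the law of $h$ is the Parisi diffusion at time $q_*$, but it only saturates Plefka's condition. We run the diffusion slightly past $q_*$. Because of the atom of $\mu_\beta$, Plefka's condition becomes strict, while the self-overlap becomes slightly too small. We repair the self-overlap by adding skewness to the conditional law of $h$. The resulting complexity is positive, of order $\eps^6$.

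\medskip
\noindent\textbf{Challenge 2: The second moment.}
We must show that no correlated pair of solutions contributes more than an independent pair. To orders lower than $\eps^6$, all correlations $\rho$ contribute equally. At order $\eps^6$ we bound the exponent for pairs by a positive multiple of
\begin{equation}\label{eq:P}
P(\rho)=(1-\rho)^3+\frac{3\rho(1-\rho)^2}{1+\rho}+\frac{4\rho^3}{(1+\rho)^3},
\end{equation}
with equality at $\rho=0$. Since $4\rho/(1+\rho)^3\le16/27$ on $[0,1]$,
\begin{equation}\label{eq:Pbound}
P(\rho)\le1-3\rho^2+2\rho^3+\tfrac{16}{27}\rho^2\le1-\rho^2/3,\qquad0\le\rho\le1.
\end{equation}

\medskip
\noindent\textbf{Challenge 3: From small to high probability.}
The second moment method only gives probability $e^{-o(N)}$, and the number of solutions is not a Lipschitz function of $W$. We show that a generic small change of the empirical law makes $D\Theta$ uniformly invertible near the solutions. They then survive perturbations of $W$ of fixed size, and Gaussian concentration applies.

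\subsection{Structure of the Paper}

Section \ref{sec:profile} constructs the empirical law, and Section \ref{sec:pair} proves the inequality for pairs. Section \ref{sec:exact} adapts the law to an ancestor built in $n$ steps. Section \ref{sec:count} computes two moments of a Kac--Rice integral mollified at scale $\delta$, and proves Theorem \ref{thm:main}. The parameters are chosen in the order $\eps$, $n$, $\delta$, $N$. Section \ref{sec:high} proves Proposition \ref{prop:high}, and Appendix \ref{app} contains the random matrix estimates. Until Section \ref{sec:high}, $\beta>1$ is fixed.

\section{Construction of the Empirical Law}\label{sec:profile}

From now on $\zeta$ and $\Phi$ correspond to $\mu_\beta$, and $\zeta_*=\mu_\beta([0,q_*))\in(0,1)$. Let $\omega=(B_s)_{s\le1}$ be a standard Brownian motion, and set
\[
dX_s=\beta^2\zeta(s)\Phi_x(s,X_s)\,ds+\beta\,dB_s,\quad X_0=0,\qquad M_s=\Phi_x(s,X_s),\qquad H(s)=\E M_s^2-s.
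\]
We use the following standard facts \cite{ACprop,JT}; see also \cite[Section 2]{Lopatto}. The $x$-derivatives of $\Phi$ of positive order are bounded and continuous, and $\Phi_{xx}>0$. For $s\ge q_*$ we have $\Phi(s,x)=\log\cosh x+\beta^2(1-s)/2$. With derivatives evaluated at $(s,X_s)$, we have $M_0=0$, $dM_s=\beta\Phi_{xx}\,dB_s$ and $H'=\beta^2\E\Phi_{xx}^2-1$. For $s\ne q_*$,
\[
\frac d{ds}\E\Phi_{xx}=-\beta^2\zeta\,\E\Phi_{xx}^2,\qquad H''=\beta^4\E\bigl[\Phi_{xxx}^2-2\zeta\Phi_{xx}^3\bigr].
\]
Finally, $H$ vanishes on the support of $\mu_\beta$.

By Theorem \ref{thm:FRSB}, $H=0$ on $[0,q_*]$. Since $\zeta$ jumps from $\zeta_*$ to $1$ at $q_*$, this gives
\begin{equation}\label{eq:H}
H(q_*)=H'(q_*)=0,\qquad H''(q_*+)=-2D_0,\qquad D_0=(1-\zeta_*)\beta^4\E(1-M_{q_*}^2)^3>0.
\end{equation}
It also gives $\beta\E\Phi_{xx}=\chi(s)$ on $[0,q_*]$, where $\chi(s)=\beta\int_s^1\zeta$, because both sides have the same derivative and agree at $q_*$. By It\^o's formula,
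\begin{equation}\label{eq:V}
V_s:=X_s/\beta+\chi(s)M_s=B_s+\int_0^s\chi\,dM
\end{equation}
is a martingale on $[0,1]$.

Put $J_0=4\E(1-M_{q_*}^2)^3(1+3M_{q_*}^2)$ and define $c_0>0$ by $12D_0c_0^2=\beta^6\zeta_*J_0$. For small $\eps>0$ let
\[
q=q_*+c_0\eps^3,\qquad q_0=q-\eps^2,\qquad b=\beta(1-q),\qquad \bar m=M_{q_0},\qquad \bar h_0=\beta(V_{q_0}-b\bar m).
\]
Both $\bar m$ and $\bar h_0$ are continuous functions of $\omega$, and $\bar h_0=X_{q_0}+O(\eps^2)$.

\begin{definition}
A \emph{profile} $\lambda$ is a law of a pair $(\omega,h)$, where $\omega$ is a Brownian motion and $h\in\R$ has a bounded conditional density $p(h\mid\omega)$, such that
\[
\E h^8<\infty,\qquad \E[m\mid\omega]=\bar m,\qquad \E m^2=q.
\]
Its \emph{center} is $\bar h=\E[h\mid\omega]$. We set
\[
v=\frac{h-\bar h}{\beta\eps},\qquad u=\frac{m-\bar m}\eps=U(v),\qquad U(v)=\frac{\tanh(\bar h+\beta\eps v)-\bar m}{\eps},\qquad \Delta=vU-U'.
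\]
Let $e^f$ be the conditional density of $v$ with respect to $\gamma$. The \emph{complexity} of $\lambda$ is
\[
\Sigma(\lambda)=k^2-\E f,\qquad k=\tfrac12\E\Delta(v)=\tfrac12(\E uv-b).
\]
\end{definition}

For every profile, $U'(v)=\alpha$, $\E\alpha=b$, $\E u^2=1$ and $\E[u\mid\omega]=\E[v\mid\omega]=0$.

\begin{proposition}\label{prop:profile}
For small $\eps$ there is a profile $\lambda_0$ with center $\bar h_0$ such that
\begin{equation}\label{eq:plefka}
\E\alpha^2=1-(2D_0c_0+o(1))\eps^3
\end{equation}
and
\begin{equation}\label{eq:f}
k=O(\eps^2),\qquad |f|\le C\eps(1+|v|),\qquad \psi:=f-k\Delta=o(\eps^3).
\end{equation}
\end{proposition}

\subsection{Proof of Proposition \ref{prop:profile}}

Write $x=X_{q_0}(\omega)$ and $T_j=\tanh^{(j)}(\bar h_0)$.

\emph{Step 1: the transition density.} Let $p^*(\cdot\mid\omega)$ be the density of $X_q$ given $X_{q_0}=x$. Since $M$ and $V$ are martingales and $\chi(q)=b$, the means of $m$ and $h$ under $p^*$ are $\bar m$ and $\bar h_0$. However, $\E m^2=q+H(q)<q$.

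Write $X_{q_0+\eps^2t}=x+\beta\eps\tilde B_t$ for $0\le t\le1$. By \eqref{eq:PDE} and It\^o's formula, the Girsanov exponent of the law of $\tilde B$ with respect to Wiener measure is
\[
\int_{q_0}^q\zeta(s)\,d\Phi(s,X_s)=\int\bigl[\Phi(q,x+\beta\eps\tilde B_1)-\Phi(q_0+\eps^2t,x+\beta\eps\tilde B_t)\bigr]\nu(dt),
\]
where $\nu$ is the image of $\mu_\beta$ under $s\mapsto\eps^{-2}\max(s-q_0,0)$. As $\eps\to0$ we have $\nu\to\zeta_*\delta_0+(1-\zeta_*)\delta_1$, so $\zeta_j:=\int(1-t^j)\,\nu(dt)\to\zeta_*$.

The exponent is bounded by $C\eps(1+\sup|\tilde B|)$. By Taylor's formula it is the sum of a constant, a linear functional of $\tilde B$ of order $\eps$, and
\begin{equation}\label{eq:nonlinear}
\frac{\beta^2\eps^2T_1}2\int(\tilde B_1^2-\tilde B_t^2)\,\nu(dt)+\frac{\beta^3\eps^3T_2}6\int(\tilde B_1^3-\tilde B_t^3)\,\nu(dt)+O\bigl(\eps^4(1+\sup|\tilde B|)^4\bigr).
\end{equation}
The linear functional is removed by a Cameron--Martin shift of order $\eps$. This adds to \eqref{eq:nonlinear} a linear term of order $\eps^3$ and an error of the same form as before.

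Now condition on the endpoint $y$ of the shifted path, and average over the Brownian bridge. For $|y|\le1/\eps$, the logarithm of the average of the exponential equals the average of the exponent up to $O(\eps^4)$. For $|y|>1/\eps$ the same estimate is trivial, since our $O(\eps^4)$ allows polynomial factors. We obtain a cubic polynomial in $y$, with quadratic and cubic coefficients $\beta^2\eps^2\zeta_2T_1/2$ and $\beta^3\eps^3\zeta_3T_2/6$, and with a linear coefficient of order $\eps^3$. In particular $v-y=O(\eps^3)$. Let $e^{f^*}$ be the density of $v$ with respect to $\gamma$ under $p^*$. The identities $\int e^{f^*}d\gamma=1$ and $\int ve^{f^*}d\gamma=0$ determine the constant and linear coefficients, and give
\begin{equation}\label{eq:fstar}
f^*=\frac{\beta^2\eps^2\zeta_2T_1}2(v^2-1)+\frac{\beta^3\eps^3\zeta_3T_2}6(v^3-3v)+O(\eps^4).
\end{equation}
The bound on the Girsanov exponent gives $|f^*|\le C\eps(1+|v|)$.

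\emph{Step 2: adding skewness.} The operator $Lg=\tanh''\cdot g'''-\tanh'''\cdot g''$ annihilates $1$, $h$ and $m$. Since $m^2=1-\tanh'$,
\[
L(m^2)=(\tanh''')^2-\tanh''\tanh''''=4(1-m^2)^3(1+3m^2).
\]
Let $w$ be the $N(\bar h_0,\beta^2\eps^2)$ density, multiplied by a fixed smooth cutoff function of $\sqrt\eps\,v$ that equals one on $[-1,1]$ and vanishes outside $[-2,2]$. Define
\[
p_0=p^*+\theta L^*w,\qquad L^*w=-(w\tanh'')'''-(w\tanh''')''.
\]
The total mass and the conditional means of $h$ and $m$ are unchanged, while $\E m^2$ increases by $\theta(J_0+o(1))$. Choose $\theta$ so that $\E m^2=q$. By \eqref{eq:H} and the definition of $c_0$,
\[
\theta=(1+o(1))\beta^6\zeta_*\eps^6/12.
\]
The ratio of $\theta L^*w$ to the $N(\bar h_0,\beta^2\eps^2)$ density is $\theta(\beta\eps)^{-3}T_2(v^3-3v)+O(\eps^4)$. It is bounded by $C\eps^3(1+|v|)^3$ and vanishes for $|v|>2\eps^{-1/2}$. Hence $p_0$ is positive and defines a profile $\lambda_0$ with $|f|\le C\eps(1+|v|)$. Also $\E\alpha^2=1+H'(q)+O(\theta)$, which is \eqref{eq:plefka}.

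\emph{Step 3: comparison with $\Delta$.} The cubic coefficient in \eqref{eq:fstar} has become $\beta^3\eps^3\zeta_*T_2/4+o(\eps^3)$. Taylor's formula and $\E[u\mid\omega]=0$ give
\[
U=\beta T_1v+\frac{\eps\beta^2T_2}2(v^2-1)+O(\eps^2),\qquad
\Delta=\beta T_1(v^2-1)+\frac{\eps\beta^2T_2}2(v^3-3v)+O(\eps^2).
\]
Thus $f=k'\Delta+o(\eps^3)$ with $k'=\beta\zeta_2\eps^2/2$. From $\E u^2=1$ we get $\beta^2\E T_1^2=1+O(\eps^2)$. As $\int\Delta\,d\gamma=0$,
\[
2k=\E\int\Delta e^f\,d\gamma=k'\,\E\int\Delta^2\,d\gamma+o(\eps^3)=2k'+o(\eps^3).
\]
This proves \eqref{eq:f}. \qed

\section{The Inequality for Pairs}\label{sec:pair}

A \emph{coupling} of a profile $\lambda$ is a law $\pi$ of $(\omega,h,h')$ under which $(\omega,h)$ and $(\omega,h')$ both have law $\lambda$. Let $\lambda^{(2)}$ be the coupling in which $h$ and $h'$ are independent given $\omega$. In this section $u',v'$ are the variables attached to $h'$. Put
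\[
\Xi=\bigl(uu',\tfrac12(uv'+vu'),vv'\bigr),\qquad R=(\rho,\kappa,r)=\E_\pi\Xi.
\]
We call $\pi$ \emph{admissible} if $\E_\pi uv'=\E_\pi vu'$ and $0\le\rho<1$. Define
\[
u_\pm=\frac{u\pm u'}{\sqrt{2(1\pm\rho)}},\qquad v_\pm=\frac{v\pm v'}{\sqrt{2(1\pm\rho)}},\qquad \Delta_\pm=u_\pm v_\pm-\frac{U'(v)+U'(v')}2.
\]
Then $\E_\pi u_\pm^2=1$, and
\begin{equation}\label{eq:kpm}
k_\pm:=\frac12\E_\pi\Delta_\pm=\frac12\Bigl(\frac{2k+b\pm\kappa}{1\pm\rho}-b\Bigr).
\end{equation}
If $\pi_\omega$ is the conditional law of $(v,v')$, the complexity of pairs is
\[
\Sigma_2(\pi)=k_+^2+k_-^2-\E\,\KL(\pi_\omega\,\|\,\gamma_\rho).
\]
Writing out the density of $\gamma_\rho$ with respect to $\gamma\otimes\gamma$ gives
\begin{equation}\label{eq:Psi}
\begin{gathered}
\Sigma_2(\pi)-2\Sigma(\lambda)=\Psi(R)-\KL(\pi\,\|\,\lambda^{(2)}),\\
\Psi(R)=k_+^2+k_-^2-2k^2-\frac12\log(1-\rho^2)+\frac{\rho(r-\rho\,\E v^2)}{1-\rho^2}.
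\end{gathered}
\end{equation}
The function $\Psi$ is smooth for $|\rho|<1$, and it vanishes at $R=0$ together with its gradient.

We need the inequality for pairs in a form that is stable under perturbations of $\lambda_0$.

\begin{proposition}\label{prop:pair}
For all small $\eps$ we have $\Sigma(\lambda_0)>0$, and the following holds. Let $\lambda_n$ be profiles with centers $\bar h_n$ such that
\begin{equation}\label{eq:conv}
\begin{gathered}
\lambda_n\to\lambda_0\text{ in total variation},\qquad \bar h_n\to\bar h_0\text{ in }L^8,\\
\sup_n\E_{\lambda_n}h^8<\infty,\qquad \liminf_n\Sigma(\lambda_n)\ge\Sigma(\lambda_0).
\end{gathered}
\end{equation}
Then for all large $n$, every admissible coupling $\pi$ of $\lambda_n$ satisfies $\Sigma_2(\pi)\le2\Sigma(\lambda_n)$.
\end{proposition}

\subsection{Auxiliary Lemmas}

In this subsection the profile is $\lambda_0$. For free parameters $\bk=(k_+,k_-)$ and $\bl=(l_+,l_-)$, and for $\iota\in\{0,1\}$, define
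\begin{align*}
\varphi&=\sum_\pm\bigl(k_\pm\Delta_\pm+l_\pm u_\pm^2\bigr)+\iota\bigl(\psi(v)+\psi(v')\bigr),\\
\Lambda_\iota(\rho,\bk,\bl)&=-\sum_\pm(k_\pm^2+l_\pm)-2\iota\,\E_{\lambda_0}\psi+\E\log\int e^\varphi\,d\gamma_\rho.
\end{align*}
If $\rho$ and $\bk$ are those of $\pi$, the Donsker--Varadhan inequality gives
\begin{equation}\label{eq:DV}
\Sigma_2(\pi)\le\Lambda_\iota(\rho,\bk,\bl)\quad\text{for all }\bl\text{ and }\iota.
\end{equation}
The function $\Lambda_0$ can be defined for any profile, depends only on its center, and satisfies \eqref{eq:DV}.

Let $a=\int U'd\gamma$ and $\vartheta=\int U''d\gamma$, which are functions of $\omega$. Put $A_j=\E a^j$ and $\Gamma=\E\vartheta^2/2$. As $\eps\to0$, the numbers $A_j$ and $\Gamma/\eps^2$ have positive limits. Define
\[
\Gamma_+=\frac{1+\rho^2}{1+\rho}\,\Gamma,\qquad \Gamma_-=(1+\rho)\Gamma,\qquad k_\pm^\circ=k+\frac{\Gamma-\Gamma_\pm}{2A_3}.
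\]
Below, $\nabla$ is the gradient in $(\bk,\bl)$, and $P$ is the function \eqref{eq:P}.

\begin{lemma}\label{lem:expand}
Uniformly in $\rho\in[0,1)$ and $\iota\in\{0,1\}$,
\begin{equation}\label{eq:exp1}
\Lambda_\iota(\rho,\bk^\circ,0)=\frac{\Gamma^3}{12A_3^2}P(\rho)+o(\eps^6),\qquad \nabla\Lambda_\iota(\rho,\bk^\circ,0)=o(\eps^3).
\end{equation}
Moreover $\Sigma(\lambda_0)=\Gamma^3/(24A_3^2)+o(\eps^6)$, and
\begin{equation}\label{eq:exp2}
\Lambda_1(\rho,\bk^\circ,0)\le2\Sigma(\lambda_0)-c\eps^6\rho^2,\qquad \nabla\Lambda_1(\rho,\bk^\circ,0)=o(\eps^3)\rho.
\end{equation}
\end{lemma}

\begin{proof}
Under $\gamma_\rho$ the variables $v_\pm$ are independent standard Gaussians. With $\sigma_\pm=\sqrt{(1\pm\rho)/2}$, we have $v=\sigma_+v_++\sigma_-v_-$ and $v'=\sigma_+v_+-\sigma_-v_-$. Write $U=av+\frac\vartheta2(v^2-1)+U_*$. Then $U_*$ and $U_*'$ are $O(\eps^2)$, and $U_*$ is orthogonal to the Hermite polynomials of degrees one and two. Hence
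\begin{align*}
u_+&=av_++\frac{\vartheta}{2\sigma_+}\bigl(\sigma_+^2(v_+^2-1)+\sigma_-^2(v_-^2-1)\bigr)+O(\eps^2),\\
u_-&=av_-+\vartheta\sigma_+v_+v_-+O(\eps^2).
\end{align*}
By the mean value theorem this is uniform as $\rho\to1$, and $|u_\pm|\le C(1+|v_+|+|v_-|)$. If $\partial_\pm$ is the derivative in $v_\pm$, then
\[
\partial_+u_+=\partial_-u_-=\tfrac12\bigl(U'(v)+U'(v')\bigr),\qquad \partial_-u_+\,\partial_+u_-=\tfrac14\bigl(U'(v)-U'(v')\bigr)^2.
\]
Therefore, up to errors $O(\eps^4)$, with integrals against $\gamma_\rho$,
\begin{equation}\label{eq:moments}
\E\!\int u_\pm^2=A_2+\Gamma_\pm,\qquad \E\!\int(\partial_\pm u_\pm)^2=A_2+(1+\rho)\Gamma,\qquad \E\!\int\partial_-u_+\,\partial_+u_-=(1-\rho)\Gamma.
\end{equation}
In the rest of the proof $\bk=\bk^\circ=O(\eps^2)$ and $\bl=0$. Then $\varphi=O(\eps^2)$ and $|\varphi|\le C\eps(1+v_+^2+v_-^2)$, which justifies expanding $e^\varphi$ under the integral.

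\emph{The gradient.} Up to $O(\eps^2)$, the functions $u_\pm^2-a^2v_\pm^2$ and $\Delta_\pm-a(v_\pm^2-1)$ are odd polynomials with coefficients of order $\eps$. Expanding to first order in $\varphi$, we find
\[
\partial_{l_\pm}\Lambda_\iota=A_2+\Gamma_\pm+2A_3k_\pm-1+o(\eps^3),\qquad \partial_{k_\pm}\Lambda_\iota=2(A_2-1)k_\pm+o(\eps^3).
\]
For $\rho=0$ and $\iota=1$ we have $k_\pm=k$ and $\varphi=f(v)+f(v')$, so the tilted measure is exactly $\lambda_0^{(2)}$. It follows that
\begin{equation}\label{eq:exact}
\Lambda_1(0,\bk^\circ,0)=2\Sigma(\lambda_0),\qquad \nabla\Lambda_1(0,\bk^\circ,0)=0,\qquad \partial_\rho\Lambda_1(0,\bk^\circ,0)=0.
\end{equation}
Indeed, the last derivative is the mean of $vv'-k(uv'+vu')$ under $\lambda_0^{(2)}$. Since $\Gamma_\pm+2A_3k_\pm$ does not depend on $\rho$, we obtain
\begin{equation}\label{eq:norm}
A_2-1=-\Gamma_\pm-2A_3k_\pm+o(\eps^3),
\end{equation}
and the second claim in \eqref{eq:exp1} follows.

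Next, $\E\alpha^2=A_2+2\Gamma+O(\eps^3)$. Together with \eqref{eq:plefka} and \eqref{eq:norm}, this gives $2A_3k=\Gamma+O(\eps^3)$. With $y=1-\rho$ and $z=\rho/(1+\rho)$ we get
\begin{equation}\label{eq:kcirc}
k_+=\frac\Gamma{2A_3}(y+2z)+O(\eps^3),\qquad k_-=\frac\Gamma{2A_3}\,y+O(\eps^3).
\end{equation}

\emph{The value.} Let $\varphi_0=\sum_\pm k_\pm\Delta_\pm$. Since $\Delta_\pm=v_\pm u_\pm-\partial_\pm u_\pm$, Gaussian integration by parts gives $\int\varphi_0=0$ and
\[
\int\varphi_0^2=\sum_\pm k_\pm^2\int\bigl(u_\pm^2+(\partial_\pm u_\pm)^2\bigr)+2k_+k_-\int\partial_-u_+\,\partial_+u_-.
\]
Also $\int\varphi_0^3=8a^3(k_+^3+k_-^3)+O(\eps^7)$. By \eqref{eq:moments}, \eqref{eq:norm} and \eqref{eq:kcirc}, up to $o(\eps^6)$,
\begin{align*}
\Lambda_0&=\sum_\pm k_\pm^2\Bigl(A_2-1+\frac{\Gamma_\pm+(1+\rho)\Gamma}2\Bigr)+\Gamma yk_+k_-+\frac43A_3(k_+^3+k_-^3)\\
&=-\frac23A_3(k_+^3+k_-^3)+\Gamma zk_+^2+\Gamma yk_+k_-\\
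&=\frac{\Gamma^3}{12A_3^2}\bigl[-(y+2z)^3-y^3+3z(y+2z)^2+3y^2(y+2z)\bigr].
\end{align*}
The bracket equals $y^3+3y^2z+4z^3=P(\rho)$.

As $\psi=o(\eps^3)$ and $\varphi_0=a\sum_\pm k_\pm(v_\pm^2-1)+O(\eps^3)$,
\[
\Lambda_1-\Lambda_0=2\,\E\int\psi(v)\Bigl(1+a\sum_\pm k_\pm(v_\pm^2-1)\Bigr)d\gamma_\rho-2\,\E\int\psi(v)\bigl(1+ak(v^2-1)\bigr)d\gamma+o(\eps^6).
\]
The conditional mean of $v_\pm^2-1$ given $v$ is $\sigma_\pm^2(v^2-1)$, and $\sigma_+^2k_++\sigma_-^2k_-=k$. So the two integrals cancel. This proves \eqref{eq:exp1}, and \eqref{eq:exact} gives the value of $\Sigma(\lambda_0)$.

\emph{Small $\rho$.} In the variables $(v,v')$, the functions $\Delta_\pm$ and $u_\pm^2$ and the density of $\gamma_\rho$ are analytic in $\rho$, and so is $\bk^\circ$. The proof of \eqref{eq:exp1} used only Taylor expansions, with remainders bounded in absolute value, and Gaussian identities, which continue analytically. Thus \eqref{eq:exp1} holds on a fixed complex disc around $\rho=0$, and its errors are analytic there. Take $\iota=1$. By \eqref{eq:exact} and $P'(0)=0$, the first error has zero derivative at $0$, and the second error vanishes at $0$. By Cauchy's estimates, the first error differs from its value at $0$ by $o(\eps^6)\rho^2$, and the second is $o(\eps^3)\rho$. For $\rho$ bounded away from zero these two bounds are immediate. Now \eqref{eq:Pbound} gives \eqref{eq:exp2}.
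\end{proof}

We will use a weighted form of Pinsker's inequality. If $\E_\nu g=0$, then
\begin{equation}\label{eq:pinsker}
(\E_\pi g)^2\le\tfrac23\bigl(\E_\pi g^2+2\E_\nu g^2\bigr)\KL(\pi\,\|\,\nu).
\end{equation}
It follows from the Cauchy--Schwarz inequality and the classical bound $t\log t-t+1\ge\frac{3(t-1)^2}{2(t+2)}$.

\begin{lemma}\label{lem:global}
For small $\eps$ the following hold.
\begin{itemize}
\item[(i)] If $\pi$ is an admissible coupling of $\lambda_0$ with $\rho\le1/2$, then $\Sigma_2(\pi)\le2\Sigma(\lambda_0)-c_\eps|R|^2$.
\item[(ii)] If $\lambda$ is a profile whose center is close enough to $\bar h_0$ in $L^1$, and $\pi$ is an admissible coupling of $\lambda$ with $\rho\ge1/2$, then $\Sigma_2(\pi)\le2\Sigma(\lambda_0)-c_\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
We choose $\bl$ in \eqref{eq:DV} according to the size of $\bk$. Let $\theta>0$ be a small constant independent of $\eps$.

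\emph{Case $|\bk|\le\theta$.} For $|\bk|,|\bl|\le C\theta$, the Hessian of $\Lambda_\iota$ in $(\bk,\bl)$ is computed from the covariances of $\Delta_\pm$ and $u_\pm^2$ under the tilted measure. Up to $O(\theta+\eps)$ it consists of two diagonal blocks
\[
\begin{pmatrix}0&2A_3\\2A_3&2A_4\end{pmatrix},
\]
one for $(k_+,l_+)$ and one for $(k_-,l_-)$. Take $\bl=-(A_3/A_4)(\bk-\bk^\circ)$. The quadratic term in Taylor's formula is then $-(A_3^2/A_4+O(\theta+\eps))|\bk-\bk^\circ|^2$. Therefore
\[
\Lambda_\iota(\rho,\bk,\bl)\le\Lambda_\iota(\rho,\bk^\circ,0)+C|\nabla\Lambda_\iota(\rho,\bk^\circ,0)|^2-c|\bk-\bk^\circ|^2.
\]
By Lemma \ref{lem:expand} and \eqref{eq:Pbound},
\begin{equation}\label{eq:small}
\Lambda_1\le2\Sigma(\lambda_0)-c\eps^6\rho^2-c|\bk-\bk^\circ|^2,\qquad\text{and}\qquad \Lambda_0\le2\Sigma(\lambda_0)-c\eps^6\ \text{ if }\rho\ge\tfrac12.
\end{equation}

\emph{Case $|\bk|>\theta$.} Take $\iota=0$ and $l_\pm=-\frac23k_\pm^2$. Since $kuv-\frac23k^2u^2\le\frac38v^2$ for all real $k,u,v$, for every center we have
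\begin{equation}\label{eq:dom}
\varphi\le\sum_\pm\bigl(\beta|k_\pm|+\tfrac38v_\pm^2\bigr),\qquad \Lambda_0\le\log4+\sum_\pm\bigl(\beta|k_\pm|-k_\pm^2/3\bigr).
\end{equation}
So $\Lambda_0\le-1$ when $|\bk|\ge C$. For $|\bk|\le C$, dominated convergence and $A_2\to1$ give, uniformly in $\rho$ and $\bk$ as $\eps\to0$,
\[
\Lambda_0=-\frac12\sum_\pm\E\,G(k_\pm a)+o(1),\qquad G(t)=\log\bigl(1-2t+\tfrac43t^2\bigr)+2t+\tfrac23t^2.
\]
Here $G(0)=0$ and $G'(t)=\frac{16}9t^3/(1-2t+\frac43t^2)$, so $G>0$ away from zero. Also $a\to\beta(1-M_{q_*}^2)>0$. Hence $\Lambda_0\le-c$ throughout this case.

\emph{Proof of} (i). By \eqref{eq:kpm}, $|\kappa|\le C(\rho+|\bk-\bk^\circ|)$. Since $R$ is bounded and $\Sigma(\lambda_0)>0$, the two cases give
\[
\Sigma_2(\pi)-2\Sigma(\lambda_0)\le-c_\eps(\rho^2+\kappa^2).
\]
On the other hand, $\Psi(R)\le C(\rho^2+\kappa^2+\rho|r|)$, and \eqref{eq:pinsker} with $g=vv'$ gives $\KL(\pi\,\|\,\lambda_0^{(2)})\ge r^2/(2\E v^4)$. By \eqref{eq:Psi}, the same difference is therefore at most $C(\rho^2+\kappa^2)-cr^2$. A convex combination of the two bounds proves (i).

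\emph{Proof of} (ii). Fix $\eps$ and keep the above choice of $\bl$. By \eqref{eq:dom} we may assume $|\bk|\le C$. For every center, $|u_+|\le C/\eps$ and $|u_-|\le\beta|v_-|$. As $\theta$ is small, in both cases $\varphi\le C_\eps+\frac38(v_+^2+v_-^2)$. Replacing $\bar h_0$ by $\bar h$ changes $\varphi$ by at most $C_\eps|\bar h-\bar h_0|(1+v_+^2+v_-^2)$, and $\int e^\varphi d\gamma_\rho\ge c_\eps$ by Jensen's inequality. So $\Lambda_0$ changes by at most $C_\eps\E|\bar h-\bar h_0|$. The bounds on $\Lambda_0$ in the two cases now give (ii).
\end{proof}

\subsection{Proof of Proposition \ref{prop:pair}}

Lemma \ref{lem:expand} gives $\Sigma(\lambda_0)>0$. Suppose that along a subsequence there are admissible couplings $\pi_n$ of $\lambda_n$ with $\Sigma_2(\pi_n)>2\Sigma(\lambda_n)$. By Lemma \ref{lem:global}(ii), $\rho_n\le1/2$ for large $n$. By \eqref{eq:Psi},
\begin{equation}\label{eq:violate}
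\KL(\pi_n\,\|\,\lambda_n^{(2)})<\Psi_n(R_n),
\end{equation}
so $R_n\ne0$. Pass to a subsequence along which $\pi_n\to\pi$ weakly and $R_n/|R_n|\to o$. By \eqref{eq:conv}, the variables $|\Xi|^2$ are uniformly integrable, and $\Psi_n\to\Psi$ locally in $C^3$. Thus $\pi$ is an admissible coupling of $\lambda_0$, and lower semicontinuity gives $\KL(\pi\,\|\,\lambda_0^{(2)})\le\Psi(R)$. Lemma \ref{lem:global}(i) forces $R=0$, and then $\pi=\lambda_0^{(2)}$.

Let $S$ be the covariance matrix of $\Xi$ under $\lambda_0^{(2)}$. It is invertible, because the three components of $\Xi$ are linearly independent. Put $t=S^{-1}o$. Apply \eqref{eq:pinsker} to $g=t\cdot\Xi$, which has mean zero under $\lambda_n^{(2)}$. This gives
\[
\KL(\pi_n\,\|\,\lambda_n^{(2)})\ge\bigl(\tfrac12\,o\cdot S^{-1}o-o(1)\bigr)|R_n|^2.
\]
With \eqref{eq:violate} we get $o\cdot\nabla^2\Psi(0)o\ge o\cdot S^{-1}o$.

Now define $\Xi_K$ as $\Xi$, with $v$ and $v'$ truncated at level $K$ and recentered given $\omega$. For small $s$ of a suitable sign, $(1+s\,t\cdot\Xi_K)\lambda_0^{(2)}$ is an admissible coupling of $\lambda_0$. Its overlap vector is $s\,\E[\Xi\,(t\cdot\Xi_K)]$, and its relative entropy is $\frac12s^2\E(t\cdot\Xi_K)^2+O(s^3)$. Apply Lemma \ref{lem:global}(i), and let $s\to0$ and then $K\to\infty$. We obtain $o\cdot\nabla^2\Psi(0)o\le o\cdot S^{-1}o-2c_\eps$, a contradiction. \qed

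\section{Discretization of the Ancestor}\label{sec:exact}

Fix $\eps$ so small that Propositions \ref{prop:profile} and \ref{prop:pair} apply and $\E_{\lambda_0}\alpha^2<1$. Constants may now depend on $\eps$. For large $n$ let $\tau=q_0/n$, and for $1\le j\le n$ define
\[
e_j=\frac{M_{j\tau}-M_{(j-1)\tau}}{\sqrt\tau},\qquad z_j=\frac{B_{(j+1)\tau}-B_{j\tau}}{\sqrt\tau},\qquad w_j=z_j+\sum_{l<j}\E[z_le_j]\,e_l.
\]
The $e_j$ are bounded. They are orthonormal, because $H=0$ on $[0,q_0]$. The $z_j$ are independent standard Gaussians, and $z_j$ is independent of the path up to time $j\tau$. In Section \ref{sec:count}, $W$ will map a vector of independent copies of $e_j$ approximately to the corresponding copies of $w_j$. It will therefore map $\bar m=\sqrt\tau\sum_je_j$ to $V^{(n)}=\sqrt\tau\sum_jw_j$.

For $l<j$, $\E[z_le_j]$ vanishes unless $l=j-1$, in which case it is the average $\chi_j$ of $\chi$ over $[(j-1)\tau,j\tau]$. By \eqref{eq:V} and the Burkholder--Davis--Gundy inequality,
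\begin{equation}\label{eq:Vn}
V^{(n)}=B_{q_0+\tau}-B_\tau+\sum_{j=1}^{n-1}\chi_{j+1}(M_{j\tau}-M_{(j-1)\tau})\longrightarrow V_{q_0}\quad\text{in }L^p\text{ for every }p<\infty.
\end{equation}
Set $\bar h_n=\beta(V^{(n)}-b\bar m)$.

Given a profile with center $\bar h_n$, put $e_{n+1}=u$ and $w_{n+1}=v+bu$. The variables $e_1,\dots,e_{n+1}$ are orthonormal, and their span $\mathcal E$ contains $m$. In analogy with \eqref{eq:jac}, define a linear map $\mathsf T\colon\mathcal E\to L^2$ by
\[
\mathsf Te_j=w_j-be_j+2\beta\,\E[me_j]\,m.
\]
It satisfies $\E[e\,\mathsf Te']=\E[e'\,\mathsf Te]$. Define a symmetric bilinear form on $\mathcal E\times\mathcal E$ by
\begin{equation}\label{eq:Q}
Q\bigl((e,d),(e',d')\bigr)=\E\bigl[\alpha(\mathsf Te+d)(\mathsf Te'+d')\bigr]-\E[ed']-\E\bigl[e'(\mathsf Te+d)\bigr].
\end{equation}
We will see that an approximate null vector of $D\Theta$ produces an approximate null vector of $Q$.

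\begin{proposition}\label{prop:exact}
There are profiles $\lambda_n$ with centers $\bar h_n$ that satisfy \eqref{eq:conv}, and for which $Q$ is nondegenerate.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:exact}}

\emph{Step 1: moving the center.} Let $J=J(\omega)=[\bar h_0-1,\bar h_0+1]$. By \eqref{eq:f}, $p_0\ge c$ on $J$. The basis of $\operatorname{span}\{1,h,m,m^2\}\subset L^2(J)$ dual to $1,h,m,m^2$ has supremum norm at most $K(\omega)=Ce^{C|\bar h_0|}$, where $C\ge1$. To see this for $\bar h_0\ge0$, use the basis formed by $1$, $h-\bar h_0$, $e^{2\bar h_0}(1-m)$ and $e^{4\bar h_0}(1-m)^2$. Its Gram matrix is invertible, is continuous in $\bar h_0$, and has an invertible limit as $\bar h_0\to\infty$. The case $\bar h_0\le0$ is symmetric. All moments of $K$ are finite.

Let $s_n\downarrow0$ and $t=s_n/K(\omega)$. The density
\[
(1-t)\,p_0(h\mid\omega)+t\,p_0\bigl(h-(\bar h_n-\bar h_0)/t\mid\omega\bigr)
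\]
has mean $\bar h_n$. Its means of $m$ and $m^2$ differ from those of $p_0$ by at most $2t$. We restore these two means by adding a combination of the dual basis, which is supported on $J$ and bounded by $4s_n$. For large $n$ the result $p_n$ is at least $c/2$ on $J$, and defines a profile with center $\bar h_n$.

These profiles converge to $\lambda_0$ in total variation. By \eqref{eq:Vn}, we can let $s_n\to0$ so slowly that $s_n^{-7}\E[K^7(\bar h_n-\bar h_0)^8]\to0$. Then the eighth moments are bounded, so $k$ and $\E v^2$ converge. Mixing translates does not decrease differential entropy, and the correction on $J$ changes it by $O(s_n)$. Hence $\limsup_n\E f$ is at most its value for $\lambda_0$, and \eqref{eq:conv} holds.

\emph{Step 2: making $Q$ nondegenerate.} Fix $n$. Let $\mathcal T$ be the space of bounded functions $g(\omega,h)$, supported on $h\in J$, that are orthogonal to $1,h,m$ in $L^2(J)$ for each $\omega$. Let $\mathcal T_0$ be the subspace on which $\E\int gm^2\,dh=\E\int ghm\,dh=0$. For $g\in\mathcal T_0$ and small $s$, the density $p_n+sg$ defines a profile with the same center, the same map $\mathsf T$ and the same $\E uv$. Its form is $Q+sQ_g$, where
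\[
Q_g\bigl((e,d),(e',d')\bigr)=\E\int g\,\alpha\,(\mathsf Te+d)(\mathsf Te'+d')\,dh.
\]
It suffices to find $g\in\mathcal T_0$ for which $Q_g$ is positive definite. Then $\det(Q+sQ_g)$ is a nonzero polynomial in $s$, and we can take $s$ outside its zeros and so small that \eqref{eq:conv} is preserved.

Suppose that no such $g$ exists. By separation, some nonzero positive semidefinite matrix is orthogonal to all the $Q_g$ with $g\in\mathcal T_0$. So there are finitely many pairs $(e^i,d^i)$, not all zero, and constants $c_1,c_2$ with the following property. With $y_i=\mathsf Te^i+d^i$, the function
\[
G=(1-m^2)\sum_iy_i^2+c_1m^2+c_2hm
\]
satisfies $\E\int gG\,dh=0$ for all $g\in\mathcal T$. Take for $g$ the component of $G$ orthogonal to $1,h,m$ in $L^2(J)$, divided by one plus its supremum over $J$. We conclude that $G(\omega,\cdot)\in\operatorname{span}\{1,h,m\}$ on $J$, almost surely.

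Each $y_i$ is a linear combination of the $e_j$ and $z_j$ with $j\le n$, and of $u$ and $v$. The monomials in $h$ and $\tanh h$ are linearly independent on $J$. The coefficient of $h^2$ in $G$ shows that no $y_i$ involves $v$. The coefficient of $m^4$ then shows that none involves $u$. The coefficient of $m^2$ now gives $\sum_iy_i^2=c_1$ almost surely. So the $y_i$ are bounded, and they involve no $z_j$. Since $v$ and the $z_j$ are absent, all $e^i$ vanish, and $y_i=d^i\in\operatorname{span}\{e_1,\dots,e_n\}$.

Let $j$ be the largest index that occurs in some $d^i$. Given the path up to time $(j-1)\tau$, the sum $\sum_iy_i^2$ is a quadratic polynomial in $e_j$ with positive leading coefficient. Since $\Phi_{xx}>0$, the variable $e_j$ has a conditional density. So the sum cannot be constant, a contradiction. \qed

\section{Moments of the Complexity}\label{sec:count}

By Propositions \ref{prop:pair} and \ref{prop:exact}, we can fix a large $n$ and a profile $\lambda=\lambda_n$, with density $p$, such that $Q$ is nondegenerate and
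\begin{equation}\label{eq:good}
\E\alpha^2<1,\qquad \Sigma:=\Sigma(\lambda)>0,\qquad \Sigma_2(\pi)\le2\Sigma\ \text{ for all admissible }\pi.
\end{equation}
Constants may now depend on $\lambda$.

We first couple $W$ with $N$ independent Brownian paths $\boldsymbol\omega=(\omega_1,\dots,\omega_N)$. Given $h\in\R^N$, every function of $(\omega,h)$, such as $e_j$, $w_j$, $u$ or $v$, defines a vector in $\R^N$, which we denote by the same letter. Let $\hat e_1,\dots,\hat e_n$ be the Gram--Schmidt orthonormalization of $e_1,\dots,e_n$, which are almost surely linearly independent. Let $\Pi_j$ be the projection onto $\{e_1,\dots,e_j\}^\perp$, and write $\Pi=\Pi_n$. With an independent GOE matrix $\tilde W$, set
\begin{equation}\label{eq:W}
W=\sum_{j=1}^n\Bigl(\hat e_j\otimes\Pi_jz_j+\Pi_jz_j\otimes\hat e_j+\sqrt2\ip{\hat e_j,z_j}\,\hat e_j\otimes\hat e_j\Bigr)+\Pi\tilde W\Pi.
\end{equation}
This is a GOE matrix. Indeed, by backward induction on $j$, conditionally on the paths up to time $j\tau$, the terms with index at least $j$ and the last term add up to a GOE matrix compressed by $\Pi_{j-1}$. The induction step uses only that $z_j$ is a standard Gaussian vector independent of those paths.

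Let $\xi=(e_1,\dots,e_n,z_1,\dots,z_n,u,v)$. Call $(\boldsymbol\omega,h)$ \emph{typical} if its empirical measure is within $\eta_N$ of $\lambda$ in the bounded Lipschitz metric, and the empirical means of
\[
\xi\xi^\top,\quad \alpha\xi\xi^\top,\quad |\xi|^4,\quad \log p
\]
are within $\eta_N$ of their expectations. We let $\eta_N\to0$ so slowly that typical pairs have $\lambda^{\otimes N}$-probability tending to one. For a typical pair, \eqref{eq:W} gives
\begin{equation}\label{eq:We}
\|We_j-w_j\|=o(1)\quad(j\le n),\qquad \|W\bar m-V^{(n)}\|=o(1).
\end{equation}

With $T$ as in \eqref{eq:jac}, call $h$ \emph{$r_0$-regular} if
\[
\|(I-T\diag(\alpha'))x\|\ge r_0\|x\|\quad\text{for all }x\in\R^N\text{ and all }\alpha'\in[0,\beta]^N\text{ with }\|\alpha'-\alpha\|\le r_0.
\]
Put $D=b^2/2-\log\beta$. Let $\mathcal G$ be the set of $r_0$-regular $h$ such that $(\boldsymbol\omega,h)$ is typical, $\|\Theta(h)\|\le2\delta$, and $|\det D\Theta(h)|\ge e^{N(D-\delta)}$. With $\phi_\delta$ the $N(0,\delta^2I)$ density on $\R^N$, define
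\[
Z=\int_{\mathcal G}\phi_\delta(\Theta(h))\,dh.
\]
Thus $e^{ND}Z$ is a mollified Kac--Rice integral, in which the determinant is replaced by a functional of the empirical law. We write $o_\delta(1)$ for a quantity that vanishes when $N\to\infty$ and then $\delta\to0$.

\begin{proposition}\label{prop:moments}
There is $r_0>0$, independent of $\delta$, such that
\[
\P\bigl(Z\ge e^{N(\Sigma-D-o_\delta(1))}\bigr)\ge e^{-No_\delta(1)}.
\]
\end{proposition}

\subsection{Auxiliary Lemmas}

For a typical pair, $\Pi m=\eps u+o(1)$. By \eqref{eq:We}, the definition of $\bar h_n$, and $\E[w_ju]=0$ for $j\le n$,
\begin{equation}\label{eq:Theta}
\Theta(h)=\eps(v+bu)+o(1)-\Pi\tilde W\Pi m,
\end{equation}
where the error is a function of $(\boldsymbol\omega,h)$. Also $\|(I-\Pi)(v+bu)\|=o(1)$. Given $(\boldsymbol\omega,h)$, let $\P_h$ be the law of $\tilde W$ tilted by $\phi_\delta(\Theta(h))$.

\begin{lemma}\label{lem:regular}
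There is $r_0>0$ such that, for all small $\delta$, $\P_h(h\in\mathcal G)\to1$ uniformly over typical pairs.
\end{lemma}

\begin{proof}
The covariance of $\Pi\tilde W\Pi m$ is at least $\eps^2-o(1)$ on the range of $\Pi$. So under $\P_h$ the vector $\Theta(h)$ is Gaussian, with covariance at most $\delta^2I$ and with mean of norm at most $C\delta^2+o(1)$. Hence $\|\Theta(h)\|\le2\delta$ with high probability, and then $Wu=v+bu+O(\delta)$.

Identify $\mathcal E$ with the span of the vectors $e_1,\dots,e_{n+1}$. By the above and \eqref{eq:We}, $T$ and $\mathsf T$ differ on $\mathcal E$ by $O(\delta)$. The tilt does not affect the compression of $W$ to $\mathcal E^\perp$. So this compression agrees with that of a GOE matrix $\hat W$. Let $Y=\hat W-\av(\alpha)I$. Then $T-Y$ maps $\mathcal E^\perp$ into $\mathcal E$, and it has bounded rank and bounded norm.

Let $\mathcal V$ be the span of the vectors in the list $\xi$. Since $\E\alpha^2<1$, Lemma \ref{lem:resolvent} applies to $Y$, with the subspace $\mathcal V+A\mathcal V$. We work on its event, and write $\mathsf R=(I-YA)^{-1}Y$. The sign $\approx$ denotes equality up to an error that is arbitrarily small when $r_0$ and $\delta$ are small and $N$ is large.

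Suppose that $h$ is not $r_0$-regular. Then $x\approx TA'x$ for some unit vector $x$ and some $A'=\diag(\alpha')$ as in the definition. The set $\mathcal S=\{i:|\alpha_i'-\alpha_i|>\sqrt{r_0}\}$ has at most $r_0N$ elements. With $s=(A'-A)x1_{\mathcal S}$ we have $A'x\approx Ax+s$. Let $e$ be the projection of $A'x$ onto $\mathcal E$, and let $d=(T-Y)(A'x-e)\in\mathcal E$. Both have bounded norm. With $y=\mathsf Te+d\in\mathcal V$,
\[
x\approx TA'x\approx y+Y(Ax+s-e).
\]
Since $(I-YA)^{-1}=I+\mathsf RA$ is bounded, this gives
\begin{equation}\label{eq:null}
x\approx y+\mathsf R(Ay+s-e).
\end{equation}

Take the inner product of \eqref{eq:null} with $x1_{\mathcal S}$. By \eqref{eq:isotropic}, $\|x1_{\mathcal S}\|^2\approx\ip{x1_{\mathcal S},y}$. The right side is at most $Cr_0^{1/4}$, because $\av(y^4)\le C$. Hence $s\approx0$. By \eqref{eq:null} and \eqref{eq:isotropic} again, $\ip{y',x}\approx\ip{y',y}$ for all $y'\in\mathcal V+A\mathcal V$ of bounded norm. For unit vectors $e',d'\in\mathcal E$ we deduce
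\begin{align*}
\ip{d',e}&=\ip{d',A'x}\approx\ip{d',Ay},\\
\ip{e',y}&\approx\ip{e',x}\approx\ip{Te',A'x}\approx\ip{\mathsf Te',Ay}.
\end{align*}
By typicality and \eqref{eq:Q}, these relations say that $Q((e,d),\cdot)\approx0$. As $Q$ is nondegenerate, $e\approx0$ and $d\approx0$. Then \eqref{eq:null} gives $x\approx0$, which contradicts $\|x\|=1$.

So $h$ is $r_0$-regular. The matrices $I-TA$ and $I-YA$ are bounded, have bounded inverses, and differ by a matrix of bounded rank. Their determinants therefore agree in absolute value up to a bounded factor. The required bound on $\det D\Theta(h)$ follows from \eqref{eq:det}.
\end{proof}

\begin{lemma}\label{lem:persist}
There is $r_1>0$, depending only on $r_0$ and $\beta$, with the following property. Let $h$ be $r_0$-regular, let $\|W'-W\|_{\op}\le r_1$, and define $\Theta'$ using $W'$ in place of $W$. Then $\Theta'$ is injective on $\mathcal B(h)=\{h':\|\tanh h'-m\|\le r_1\}$. If $\|\Theta'(h)\|<r_0r_1/(4\beta)$, then $\Theta'$ has a zero within distance $2\beta\|\Theta'(h)\|/r_0$ of $h$.
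\end{lemma}

\begin{proof}
For $h^1,h^2\in\mathcal B(h)$ we have the identity
\[
\Theta'(h^1)-\Theta'(h^2)=\beta^{-1}\bigl(I-T'\diag(\alpha')\bigr)(h^1-h^2),
\]
where
\[
\alpha'=\beta\,\frac{m^1-m^2}{h^1-h^2},\qquad T'=W'-\beta(1-\|m^1\|^2)I+\beta\,m^2\otimes(m^1+m^2).
\]
Here $m^j=\tanh h^j$, and the quotient is read as a derivative where $h^1_i=h^2_i$. By the mean value theorem, $\alpha'\in[0,\beta]^N$ and $\|\alpha'-\alpha\|\le Cr_1$. Also $\|T'-T\|_{\op}\le Cr_1$. For small $r_1$, regularity gives
\[
\|\Theta'(h^1)-\Theta'(h^2)\|\ge\frac{r_0}{2\beta}\|h^1-h^2\|,
\]
and $D\Theta'$ is invertible on $\mathcal B(h)$. The set $\mathcal B(h)$ contains the closed ball of radius $r_1$ around $h$. Under the stated bound, $\|\Theta'\|$ is larger on the boundary of this ball than at $h$. So its minimum is attained in the interior, at a zero of $\Theta'$. The last display bounds the distance from this zero to $h$.
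\end{proof}

\subsection{Proof of Proposition \ref{prop:moments}}

\emph{First moment.} The vector $\tilde Wx$ has covariance $\|x\|^2I+x\otimes x$. By \eqref{eq:Theta}, for a typical pair,
\[
\frac1N\log\E[\phi_\delta(\Theta(h))\mid\boldsymbol\omega]=\ell+o_\delta(1),
\]
where, using $\E uv=2k+b$,
\begin{align}
\ell&=-\frac12\log(2\pi\eps^2)-\frac12\E(v+bu)^2+\frac14\bigl(\E\,u(v+bu)\bigr)^2\notag\\
&=-\frac12\log(2\pi\eps^2)-\frac12\E v^2+k^2-\frac{b^2}2.\label{eq:ell}
\end{align}
On typical pairs, $dh=e^{-N\E\log p+o(N)}\prod_ip(h_i\mid\omega_i)\,dh_i$. Moreover,
\[
-\E\log p=-\E f+\tfrac12\log(2\pi\beta^2\eps^2)+\tfrac12\E v^2,
\]
so $\ell-\E\log p=\Sigma-D$. With Lemma \ref{lem:regular} we obtain
\begin{equation}\label{eq:first}
\E Z=e^{N(\Sigma-D+o_\delta(1))}.
\end{equation}

\emph{Reduction of the second moment.} Let $\nu(dh)=1_{\mathcal G}\,\phi_\delta(\Theta(h))\,dh$. We have $\iint\ip{u,u'}\,d\nu\,d\nu\ge0$, and $\ip{u,u'}\le2$ on $\mathcal G\times\mathcal G$. Therefore
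\[
Z^2\le(2N+1)\,(\nu\otimes\nu)\{\ip{u,u'}\ge-1/N\}.
\]
For $h\in\mathcal G$, Lemma \ref{lem:persist} and the change of variables formula give
\begin{equation}\label{eq:ball}
\nu(\mathcal B(h))\le e^{-N(D-\delta)}\int_{\mathcal B(h)}\phi_\delta(\Theta)\,|\det D\Theta|\le e^{-N(D-\delta)}.
\end{equation}
So the pairs with $h'\in\mathcal B(h)$ have mean $\nu\otimes\nu$-mass at most $e^{-N(D-\delta)}\E Z$. Since $\Sigma>0$, this is at most $(\E Z)^2$ for small $\delta$. The remaining pairs satisfy $-1/N\le\ip{u,u'}\le1-c$, with $c$ independent of $\delta$. For them we drop all conditions in $\mathcal G$ except typicality.

\emph{The density for pairs.} Let $R$ be the empirical mean of $\Xi$, and put $\mathsf a=\ip{u,v'}-\ip{v,u'}$. Up to $o(1)$, the vectors $u_\pm$ are orthonormal. After the orthogonal change of variables to $(\Theta(h)\pm\Theta(h'))/\sqrt2$, equation \eqref{eq:Theta} gives the two vectors
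\[
\eps\sqrt{1\pm\rho}\,\bigl(v_\pm+bu_\pm-\Pi\tilde W\Pi u_\pm\bigr)+o(1).
\]
In an orthonormal basis containing $u_+$ and $u_-$, the coordinates of $\tilde Wu_+$ and $\tilde Wu_-$ are independent, except for the relation $\ip{u_-,\tilde Wu_+}=\ip{u_+,\tilde Wu_-}$. The corresponding coordinates of $v_\pm+bu_\pm$ are
\[
\ip{u_-,v_+}=\frac{\mathsf a}{2\sqrt{1-\rho^2}},\qquad \ip{u_+,v_-}=-\frac{\mathsf a}{2\sqrt{1-\rho^2}},
\]
up to $o(1)$. They have opposite signs, so they contribute a factor at most $e^{-cN\mathsf a^2/\delta^2+o(N)}$. The other coordinates are treated as in \eqref{eq:ell}. We obtain
\begin{align*}
\frac1N\log\E[\phi_\delta(\Theta(h))\phi_\delta(\Theta(h'))\mid\boldsymbol\omega]
&\le\sum_\pm\Bigl(-\frac12\log\bigl(2\pi\eps^2(1\pm\rho)\bigr)-\frac{\|v_\pm\|^2}2+k_\pm^2-\frac{b^2}2\Bigr)-\frac{c\mathsf a^2}{\delta^2}+o_\delta(1)\\
&=2\ell+\Psi(R)-c\mathsf a^2/\delta^2+o_\delta(1).
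\end{align*}

\emph{Large deviations.} Change measure to $(\lambda^{(2)})^{\otimes N}$, as for the first moment. The mean mass of the remaining pairs is then at most
\[
e^{2N(\Sigma-D+o_\delta(1))}\,\E_{(\lambda^{(2)})^{\otimes N}}\Bigl[e^{N(\Psi(R)-c\mathsf a^2/\delta^2)};\ \text{both pairs typical},\ -\tfrac1N\le\rho\le1-c\Bigr].
\]
Fix $\theta>0$. On this event, for large $N$, the empirical measure of $(\boldsymbol\omega,h,h')$ lies in the set of laws that satisfy $-\theta\le\rho\le1-c$, and whose two marginals are within $\theta$ of $\lambda$ and satisfy $\E|\xi|^4\le C$. Since $\xi$ is a continuous function of $(\omega,h)$, this set is weakly closed, and $R$ and $\mathsf a$ are bounded and continuous on it.

Apply Sanov's theorem and the upper bound in Varadhan's lemma \cite[Theorem 6.2.10 and Exercise 4.3.11]{DZ}. Then let $\theta\to0$ and $\delta\to0$, using that relative entropy has compact level sets. The exponential rate of the last expectation is at most
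\[
\sup_{\pi\text{ admissible}}\bigl(\Psi(R)-\KL(\pi\,\|\,\lambda^{(2)})\bigr)+o_\delta(1).
\]
By \eqref{eq:Psi} and \eqref{eq:good}, the supremum is at most zero. Thus $\E Z^2\le e^{No_\delta(1)}(\E Z)^2$. The Paley--Zygmund inequality and \eqref{eq:first} complete the proof. \qed

\subsection{Proof of Theorem \ref{thm:main}}

On the event in Proposition \ref{prop:moments}, choose a maximal subset of $\mathcal G$ whose magnetizations are at mutual distance greater than $r_1$. The corresponding sets $\mathcal B(h)$ cover $\mathcal G$. By \eqref{eq:ball}, the subset has at least $e^{N\Sigma/2}$ elements when $\delta$ is small.

Fix a small $r_2>0$ and let $\delta\le r_2$. If $\|W'-W\|_{\op}\le2r_2$, then $\|\Theta'(h)\|\le4r_2$ on $\mathcal G$. By Lemma \ref{lem:persist}, the TAP equations for $W'$ have at least $e^{N\Sigma/2}$ solutions at mutual distance at least $r_1/2$. The field of each lies within $8\beta r_2/r_0$ of a typical $h$.

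Let $\mathcal A$ be the closure of the set of matrices $W$ that occur on this event. Then $\P(W\in\mathcal A)\ge e^{-No_\delta(1)}$. The GOE density is proportional to $e^{-N\Tr W^2/4}$, so Gaussian concentration in the Frobenius distance gives
\[
\P(W\in\mathcal A)\,\P\bigl(\operatorname{dist}(W,\mathcal A)\ge r_2\bigr)\le e^{-Nr_2^2/8}.
\]
Choose $\delta$ so small that the $o_\delta(1)$ term is less than $r_2^2/16$. With probability at least $1-e^{-Nr_2^2/16}$, the conclusion of the previous paragraph then holds for every matrix within operator distance $r_2$ of $W$. This includes $W$ itself. With probability $1-e^{-cN}$, it also includes $W$ with its diagonal removed.

It remains to check the three stated properties. For small $r_2$, the quantities $\beta^2\|1-m^2\|^2$ and $\|m\|^2$ are close to $\E\alpha^2<1$ and to $q$. At a solution of \eqref{eq:TAP},
\[
F(m)=\av\bigl(\log(2\cosh h)-\tfrac12hm\bigr)+\frac{\beta^2}4(1-\|m\|^4),
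\]
which is a Lipschitz function of $h$. As $n\to\infty$ and then $\eps\to0$, the law of $h$ under $\lambda$ converges to that of $X_{q_*}$, with bounded moments, and $q\to q_*$. By It\^o's formula and the facts in Section \ref{sec:profile},
\begin{align*}
\E\log\cosh X_{q_*}&=\Phi(0,0)+\frac{\beta^2}2\int_0^{q_*}s\zeta(s)\,ds-\frac{\beta^2}2(1-q_*),\\
\E X_{q_*}M_{q_*}&=\int_0^{q_*}\bigl(\beta^2s\zeta(s)+\beta\chi(s)\bigr)ds=2\beta^2\int_0^{q_*}s\zeta(s)\,ds+\beta^2q_*(1-q_*).
\end{align*}
So the limiting value of $F$ is
\[
\log2+\Phi(0,0)-\frac{\beta^2}2\int_0^{q_*}s\zeta(s)\,ds-\frac{\beta^2}4(1-q_*^2)=\mathcal P_\beta.
\]
Taking $\eps$ small, $n$ large and $r_2$ small, in this order, proves the theorem. \qed

\section{Uniqueness at High Temperature}\label{sec:high}

\begin{proof}[\bf Proof of Proposition \ref{prop:high}]
Fix $L\in(2,\beta+1/\beta)$, and note that $\beta L<2$. The event $\|W\|_{\op}<L$ has probability at least $1-e^{-cN}$. For $h\ne0$ we now write
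\[
q=\|m\|^2,\qquad b=\beta(1-q),\qquad u=\frac m{\sqrt q},\qquad v=\frac h{\beta\sqrt q},\qquad 2k=\ip{u,v}-b.
\]
A nonzero solution satisfies $Wu=v+bu$. On the above event it therefore lies in
\[
\mathcal D=\{h\ne0:\ \|v\|\le L+1,\ 2(k+b)\le L\}.
\]
Since $\ip{u,v}\ge1/\beta$, we have $1/\beta+\beta(1-q)\le L$ on $\mathcal D$. So $q$ is bounded away from zero there.

We bound the mean number of these solutions by the Kac--Rice formula \cite[Chapter 6]{AW}. As in \eqref{eq:ell}, the density of $\Theta(h)$ at zero is
\[
2^{-1/2}(2\pi q)^{-N/2}\exp\bigl(N(k^2-b^2/2-\|v\|^2/2)\bigr).
\]
Conditionally on $\Theta(h)=0$, the matrix $T$ differs by bounded rank from $Y=\hat W-bI$, where $\hat W$ is a GOE matrix. Let $s_i$ be the singular values of $I-YA$, and fix $\theta>0$. On $\{\|W\|_{\op}<L\}$, interlacing gives
\[
\log|\det(I-TA)|\le\frac12\sum_i\log\bigl(\min(s_i^2,C)+\theta\bigr)+C_\theta.
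\]
The sum is a $C_\theta$-Lipschitz function of the standard Gaussians that define $\hat W$. Since $\av(\alpha^2)\le\beta^2<1$, Lemma \ref{lem:resolvent} bounds the median of the right side by $N(b^2/2+C\theta+o(1))$, uniformly in $h$. By Gaussian concentration, the same bound holds for the logarithm of its exponential moment. So the mean number of nonzero solutions on our event is at most
\[
e^{C\theta N}\int_{\mathcal D}(2\pi\beta^2q)^{-N/2}e^{N(k^2-\|v\|^2/2)}\,dh.
\]

Split $\mathcal D$ into finitely many cells on which $(q,k)$ varies by at most $\theta$. On each cell, freeze $(q,k)$ at one of its values, at the cost of a factor $e^{C\theta N}$. The contribution of a cell becomes $e^{Nk^2}$ times its $\gamma^{\otimes N}$-measure in the variable $v$. Let $U(v)=\tanh(\beta\sqrt q\,v)/\sqrt q$, so that $0\le U'\le\beta$. Up to $O(\theta)$, on the cell,
\[
\|U(v)\|=1,\qquad \av(U'(v))=b,\qquad \ip{v,U(v)}=2k+b.
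\]
In particular $\|v\|\ge1/\beta-C\theta$. So the cell has measure at most $e^{-c_1N}$, with $c_1>0$ depending only on $\beta$. This settles the cells with $k^2\le c_1/2$.

For the other cells let $\bar k=\max(k,0)$, so that $\beta(\bar k+b)\le\beta L/2<1$. The map $v\mapsto v-kU(v)$ is an increasing bijection of $\R$. Hence
\[
\int(1-kU')\,e^{kvU-k^2U^2/2}\,d\gamma=1.
\]
Apply Markov's inequality to the product of these weights over the coordinates. We have
\[
-\log(1-kU')-kU'\le\frac{k^2(U')^2}{2(1-\beta\bar k)}\le\frac{k^2\beta U'}{2(1-\beta\bar k)}.
\]
So, up to $O(\theta)$, the exponential rate of the contribution of the cell is at most
\[
-\frac{k^2}2\Bigl(1-\frac{\beta b}{1-\beta\bar k}\Bigr)\le-\frac{c_1}4\Bigl(1-\frac{\beta L}2\Bigr).
\]
For small $\theta$, the mean number of nonzero solutions on our event is therefore exponentially small.
\end{proof}

\appendix

\section{Random Matrix Results}\label{app}

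The determinant in \eqref{eq:det} is the one computed in \cite{BM}; see \cite{BCG,FMM} for rigorous treatments. In the language of \cite{CLS}, the formula evaluates the logarithmic potential of the free convolution of the semicircle law with the empirical law of $1/\alpha+b$. We give a direct proof, since we also need \eqref{eq:isotropic}.

\begin{lemma}\label{lem:resolvent}
Fix $\kappa,\theta>0$ and an integer $d$. There are $C=C(\beta,\kappa)$ and $r_0>0$ with the following property. Let $\alpha\in[0,\beta]^N$ satisfy $\av(\alpha^2)\le1-\kappa$, and let $\mathcal V\subset\R^N$ be a subspace of dimension at most $d$. For a GOE matrix $W$, put
\[
b=\av(\alpha),\qquad A=\diag(\alpha),\qquad Y=W-bI.
\]
With probability tending to one, uniformly in $\alpha$ and $\mathcal V$,
\begin{equation}\label{eq:det}
\|(I-YA)^{-1}\|_{\op}\le C,\qquad \frac1N\log\det(I-YA)=\frac{b^2}2+o(1),
\end{equation}
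and the matrix $\mathsf R=(I-YA)^{-1}Y$ satisfies
\begin{equation}\label{eq:isotropic}
|\ip{x,\mathsf Rx'}|\le\theta\|x\|\|x'\|
\end{equation}
whenever each of $x,x'$ either lies in $\mathcal V$ or has at most $r_0N$ nonzero coordinates.
\end{lemma}

\begin{proof}
In this proof $|\cdot|$ and the dot product are Euclidean. For $t\in[0,1]$ let $Y_t=\sqrt t\,W-tbI$.

\emph{The spectral gap.} For $|x|=1$ put $z=A^{1/2}x$, and let $g$ be a standard Gaussian vector. The mean square increment of $2N^{-1/2}|z|\,g\cdot z$ between $z$ and $z'$ exceeds that of $z\cdot Wz$ by at least $\frac4N(|z||z'|-z\cdot z')^2$. By the Sudakov--Fernique inequality,
\[
\E\lambda_{\max}(A^{1/2}Y_tA^{1/2})\le\E\max_{|x|=1}\bigl(2\sqrt{t/N}\,|z|\,g\cdot z-tb|z|^2\bigr).
\]
For small $s,c>0$, apply the arithmetic--geometric mean inequality in coordinate $i$ with weight $1-c-st\alpha_i$. The expression under the maximum is at most
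\[
1-c+t|z|^2\Bigl(\av\Bigl(\frac{g^2\alpha}{1-c-s\alpha}\Bigr)-b-s\Bigr).
\]
The mean of the bracket is at most $-s\kappa+C(s^2+c)$, which is negative if $s$ is small and then $c$ is small. Hence $\E\lambda_{\max}\le1-c+o(1)$. By concentration on a fine grid of values of $t$, with probability $1-e^{-c'N}$,
\begin{equation}\label{eq:gap}
\|W\|_{\op}\le3,\qquad A^{1/2}Y_tA^{1/2}\le(1-c/2)I\quad\text{for all }t\in[0,1].
\end{equation}
On this event the matrices
\[
G_t=A^{1/2}(I-A^{1/2}Y_tA^{1/2})^{-1}A^{1/2},\qquad (I-Y_tA)^{-1}=I+Y_tG_t,\qquad \mathsf R_t=Y_t+Y_tG_tY_t
\]
are bounded and Lipschitz in $\sqrt t$. We also have $G_t=A+A\mathsf R_tA$ and $Y_tG_t=\mathsf R_tA$.

\emph{The diagonal.} Let $y(t)=N^{-1}\Tr G_t-b$. A superscript $(i)$ means that $\alpha_i$ is replaced by zero, which preserves \eqref{eq:gap}. The matrix $G_t^{(i)}$ is independent of the $i$th row of $W$, and its trace differs from that of $G_t$ by $O(1)$. By concentration of Gaussian quadratic forms, $(\mathsf R_t^{(i)})_{ii}=ty(t)+o(1)$ simultaneously for all $i$, with high probability. The rank-one resolvent identity gives
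\[
\bigl(1-\alpha_i(\mathsf R_t^{(i)})_{ii}\bigr)(\mathsf R_t)_{ii}=(\mathsf R_t^{(i)})_{ii}.
\]
Since $y(t)=N^{-1}\sum_i\alpha_i^2(\mathsf R_t)_{ii}$, it follows that $|y(t)|\le(1-\kappa/2)|y(t)|+o(1)$ whenever $|y(t)|$ is below a small constant. We have $y(0)=0$, and $y$ is Lipschitz in $\sqrt t$. Induction along a fine grid gives $y(t)=o(1)$ and $\max_i|(\mathsf R_t)_{ii}|=o(1)$ on $[0,1]$.

\emph{The determinant.} Since $\partial_tY_t=Y_t/(2t)-bI/2$, for $t>0$ we have
\[
\frac d{dt}\frac1N\log\det(I-Y_tA)=-\frac{\Tr(\mathsf R_tA)}{2tN}+\frac{b\Tr G_t}{2N}=\frac{b^2}2+o(1).
\]
The derivative is bounded by $C/\sqrt t$. Integrating over $t$ proves \eqref{eq:det}.

\emph{Bilinear forms.} The law of $W$ and the event \eqref{eq:gap} are invariant under conjugation by diagonal sign matrices. So the off-diagonal entries of $\mathsf R$ have mean zero on this event. For fixed unit vectors $x,x'$, it follows that $x\cdot\mathsf Rx'$ has mean $o(1)$ there. On the event it is a bounded, $C$-Lipschitz function of $W$. By Gaussian concentration for a bounded Lipschitz extension, the probability that \eqref{eq:gap} holds and $|x\cdot\mathsf Rx'|>\theta/2$ is at most $2e^{-c\theta^2N}$.

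The vectors in \eqref{eq:isotropic} lie in a union of $1+\binom N{\lfloor r_0N\rfloor}$ subspaces of dimension at most $r_0N$. The unit sphere of each has a $1/4$-net with at most $9^{r_0N}$ points. For small $r_0$, a union bound over pairs of net points proves \eqref{eq:isotropic}.
\end{proof}

\end{document}
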